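\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\f}{\mathfrak f}
\newcommand{\n}{\mathfrak n}
\newcommand{\oo}{\mathfrak o}
\newcommand{\dd}{\mathrm d}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Koml\'os--Major--Tusn\'ady rates in the invariance principle for random walks on linear groups}
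\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $\R^d$-valued cocycles over weakly contracting random walks satisfy the almost sure invariance principle with the same rates as sums of independent variables. The error is $o(n^{1/p})$ under a moment of any order $p>2$, $O((\log n)^{1/\beta})$ under a sub-exponential moment of order $\beta$, and $O(\log n)$ under an exponential moment. These bounds also hold in $L^1$. The starting point is arbitrary, the covariance may be singular, and no aperiodicity is required. The results apply to the Iwasawa cocycle and the Cartan projection of a reductive group, and for the Iwasawa cocycle the moment conditions are also necessary. The logarithmic rates are new even for the norm of a product of random matrices. The proof combines an approximate regeneration, obtained by adding a single Gaussian vector to the cocycle, with a dyadic construction for almost Gaussian laws.
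\end{abstract}

\section{Introduction}

Let $(Y_n)_{n\ge1}$ be independent and identically distributed (iid) elements of $GL_d(\R)$ with law $\mu$, and put $A_n=Y_n\cdots Y_1$. When $\mu$ is strongly irreducible and proximal, $\log\|A_n\|$ obeys a central limit theorem. This is due to Le Page \cite{LP} under an exponential moment and to Benoist and Quint \cite{BQ} under a second moment. The latter authors also treat the Iwasawa cocycle and the Cartan projection, which for $GL_d(\R)$ is the vector of the logarithms of the singular values. The almost sure invariance principle (ASIP) asks how closely the whole trajectory of such a process can follow a Gaussian random walk.

For sums of iid variables the answer was given by Koml\'os, Major and Tusn\'ady \cite{KMT} and Major \cite{Ma}, and in $\R^d$ by Einmahl \cite{Ei} and Zaitsev \cite{Za}. The error is $o(n^{1/p})$ under a moment of order $p>2$ and $O(\log n)$ under an exponential moment, and these rates are optimal.

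For the real-valued process $\log\|A_n\|$, Cuny, Dedecker and Jan \cite{CDJ} obtained rates for $p\le4$. Cuny, Dedecker and Merlev\`ede \cite{CDM18} then reached $o(n^{1/p})$ for all $p>2$ by adapting the method of Berkes, Liu and Wu \cite{BLW}. Under a sub-exponential moment of order $\beta\in\,]0,1]$ they proved in \cite{CDM24} the rate $O((\log n)^{1+2/\beta})$. This gives $(\log n)^3$ under an exponential moment, and they get $(\log n)^2$ when $\mu$ has compact support. The same two rates appear in the recent work of Barrientos and Malicet \cite{BM}, which does not assume irreducibility. The rate $O(\log n)$ is known for bounded functionals of geometrically ergodic Harris chains (Merlev\`ede and Rio \cite{MR}), but the walk on the projective space need not be a Harris chain.

Less is known for $\R^d$-valued cocycles. Using martingales, Cuny, Dedecker and Merlev\`ede \cite{CDM} obtained the rate $o(n^{1/p}(\log n)^{\frac{p+1}{2p}+\varepsilon})$ for $2<p<3$ and $o(n^{1/3}(\log n)^{1+\varepsilon})$ for $p=3$, under an aperiodicity assumption. They note that the multivariate theorem of Karmakar and Wu \cite{KW} does not give the right relation between moment and rate, and they leave open whether it can be adapted. Under an exponential moment, the spectral theorem of Gou\"ezel \cite{Go} gives $n^{1/4+\varepsilon}$.

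The goal of this paper is to obtain the iid rates for these cocycles, in every dimension and over the whole range of moments just described. For a regular function $H$ growing between $x^{2+\varepsilon}$ and $e^x$, we prove that an $H$-moment gives the rate $O(H^{-1}(n))$, both almost surely and in $L^1$ (Theorem \ref{main}). For the Iwasawa cocycle the converse holds as well (Theorem \ref{iwasawa}). This sharpens both items of Theorems 3.14 and 3.16 of \cite{CDM} (we use the numbering of the arXiv version). We do not address the results of \cite{CDM} on general martingales or on the Wasserstein distance, and we do not prove the exponential tail inequality of \cite{KMT}.

The key step of the proof is an approximate regeneration. Cut time into blocks of length $m$, and add one independent Gaussian vector of variance $m$ to the cocycle. We show that running the chain for one more block has almost the same effect on the law of the pair (position, smoothed cocycle) as adding an independent vector $Z$ to its second coordinate. The logarithm of the characteristic function of $Z$ is, approximately, $m$ times the logarithm of the leading eigenvalue of the transfer operator. Iterating, we obtain an iid sequence whose partial sums follow the cocycle, with an error that does not accumulate.

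Several other ingredients are borrowed. The spectral gap on H\"older spaces goes back to Le Page \cite{LP}. Smoothing in order to work only with small frequencies is an idea of Gou\"ezel \cite{Go}. Recovering a fixed reference law after each block is in the spirit of Korepanov \cite{Ko}. The dyadic scheme is that of \cite{KMT}, and the choice of exponential weights after truncation follows Sakhanenko \cite{Sa}.

Section \ref{sec2} contains the strong approximation for almost Gaussian sequences. Section \ref{sec3} states the results on cocycles and their applications to linear groups. The proofs are in Section \ref{sec4}, and two classical lemmas are gathered in the appendix.

\section{Strong approximation for almost Gaussian sequences}\label{sec2}

We write $|\cdot|$ for the Euclidean norm on $\R^d$ or $\C^d$ and for the operator norm. The product $z\cdot z'=\sum z_iz_i'$ is bilinear, and $\hat q(t)=\int e^{it\cdot w}q(w)\,dw$.

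\begin{Definition}
For $R,\varepsilon>0$, let $\mathcal A(R,\varepsilon)$ be the set of holomorphic functions $\Psi$ on $\{z\in\C^d:|z|<4R\}$ that are real for real $z$ and satisfy $|\Psi(z)-z\cdot z/2|\le\varepsilon|z|^3/R$.
\end{Definition}

\begin{Theorem}\label{gauss}
There are positive constants $\varepsilon_0,R_0,c,C$, depending only on $d$, with the following property. For $R\ge R_0$ and $\Psi\in\mathcal A(R,\varepsilon_0)$, there is a probability density $q$ on $\R^d$ with $\int|w|^2q(w)\,dw\le C$ such that:
\begin{enumerate}
\item $|\hat q(t)-e^{\Psi(it)}|\le Ce^{-cR^2}$ for $|t|\le R$.
\item For every $n\ge2$, one can construct iid vectors $Z_1,\dots,Z_n$ with density $q$ and iid standard Gaussian vectors $\Gamma_1,\dots,\Gamma_n$ such that
\[
\P\Big(\max_{k\le n}\Big|\sum_{i=1}^k(Z_i-\Gamma_i)\Big|>\frac{C\log n}{R}\Big)\le n^{-2}+Cne^{-cR^2}.
\]
\end{enumerate}
\end{Theorem}

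\begin{Remark}
Item 2 is close to the results of G\"otze and Zaitsev \cite{GZ} on smooth almost Gaussian distributions. Here $e^\Psi$ need not be a Laplace transform, and we give a direct proof.
\end{Remark}

\section{Cocycles over weakly contracting actions}\label{sec3}

\subsection{Definitions}

The setting is that of \cite{BQbook,CDM}. A locally compact second countable group $G$ acts continuously on a compact metric space $(X,\dd)$. We are given a continuous homomorphism $s$ from $G$ onto a finite group $F$, and a continuous map $f:X\to F$ with $f(gx)=s(g)f(x)$. The level sets of $f$ are the \emph{fibers}, and $x\sim x'$ means that $x\ne x'$ and $f(x)=f(x')$.

Let $(Y_n)_{n\ge1}$ be iid with law $\mu$ on $G$, let $A_n=Y_n\cdots Y_1$, and let $A_0$ be the identity. The law $\mu$ is \emph{$F$-adapted} if the support of $s(\mu)$ generates $F$.

Let $\sigma:G\times X\to\R^d$ be a measurable cocycle, so that $\sigma(gg',x)=\sigma(g,g'x)+\sigma(g',x)$. Put $\Lip(g)=\sup_{x\sim x'}\dd(gx,gx')/\dd(x,x')$ and
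\[
L(g)=\max\Big\{1,\ \sup_x|\sigma(g,x)|,\ \log\sup_{x\sim x'}\frac{|\sigma(g,x)-\sigma(g,x')|}{\dd(x,x')},\ \log\Lip(g)\Big\}.
\]
The moment assumptions of order $p$ in \cite{CDM} amount to $\int L^p\,d\mu<\infty$.

\begin{Definition}
The action is \emph{weakly contracting} if, for some integer $n_0\ge1$ and some $b>0$,
\begin{equation}\label{contr}
\sup_{x\sim x'}\int_G\max\Big(-b,\log\frac{\dd(gx,gx')}{\dd(x,x')}\Big)\mu^{*n_0}(dg)<0 .
\end{equation}
\end{Definition}

\begin{Remark}\label{remb}
In \cite{CDM} the condition is stated with $b=\infty$, but the proofs pass to a finite $b$ and use \eqref{contr} (see the proof of Lemma 3.3 there). By uniform integrability, the two forms are equivalent when $\log^+\Lip(g^{-1})$ is $\mu$-integrable. This holds in all the applications below.
\end{Remark}

\begin{Definition}
A continuous increasing function $H:[0,\infty[\,\to[0,\infty[$ is \emph{admissible} if, for some $p>2$ and for $x$ large enough, $H(x)/x^p$ is non-decreasing and $(\log H(x))/x$ is non-increasing.
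\end{Definition}

For such a function and large $n$, we have $c\log n\le H^{-1}(n)\le Cn^{1/p}$ and $H^{-1}(2n)\le2H^{-1}(n)$.

\subsection{Rates of convergence in the ASIP}

\begin{Theorem}\label{main}
Assume that the action is weakly contracting and that $\mu$ is $F$-adapted. Let $H$ be admissible, with $\int H(cL)\,d\mu<\infty$ for some $c>0$. Then there are $\lambda\in\R^d$ and a positive semidefinite matrix $\Sigma$ with the following property. Let $W_0$ be any $X$-valued variable independent of $(Y_n)_{n\ge1}$. On an extension of the probability space there are iid $\mathcal N(0,\Sigma)$ vectors $(N_i)_{i\ge1}$ such that
\[
\Delta_n=\max_{k\le n}\Big|\sigma(A_k,W_0)-k\lambda-\sum_{i=1}^kN_i\Big|
\]
satisfies:
\begin{enumerate}
\item $\Delta_n=O(H^{-1}(n))$ almost surely;
\item $\E\Delta_n=O(H^{-1}(n))$, uniformly in $W_0$.
\end{enumerate}
For deterministic starting points, the same sequence $(N_i)$ can be used for all points of a fiber.
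\end{Theorem}

The theorem implies the law of large numbers and the central limit theorem, so $\lambda$ and $\Sigma$ are the drift and the asymptotic covariance considered in \cite{CDM}.

\begin{Corollary}\label{cor}
Assume that the action is weakly contracting and that $\mu$ is $F$-adapted. The vectors $N_i$ can be chosen so that, almost surely and in $L^1$,
\[
\Delta_n=\begin{cases}
o(n^{1/p})&\text{if }\int L^p\,d\mu<\infty\text{ for some }p>2,\\
O((\log n)^{1/\beta})&\text{if }\int e^{cL^\beta}d\mu<\infty\text{ for some }c>0\text{ and }\beta\in\,]0,1[,\\
O(\log n)&\text{if }\int e^{cL}d\mu<\infty\text{ for some }c>0 .
\end{cases}
\]
\end{Corollary}

\begin{Remark}
Sums of iid vectors correspond to the case where $X$ is a point, so these rates are optimal in general. Moreover, the rate $o(\log n)$ is impossible for every cocycle with $L$ bounded on the support of $\mu$ and $\Sigma\ne0$. Indeed, on windows of length $\theta\log n$ in $[1,n]$, the increments of the centered cocycle are at most $C\theta\log n$. By the Erd\H os--R\'enyi law, the largest Gaussian increment on such windows eventually exceeds $c\sqrt\theta\log n$. It suffices to take $\theta$ small.
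\end{Remark}

\subsection{Applications to linear groups}

Let $G$ be a reductive real algebraic group, with the conventions of \cite{BQbook}. Thus $G_c$ is its identity component for the Zariski topology and $F=G/G_c$. We have the decompositions $G=K\exp(\mathfrak a)U=K\exp(\mathfrak a^+)K_c$, where $K$ is a maximal compact subgroup, $K_c=K\cap G_c$, $\mathfrak a$ is a Cartan subspace with Weyl chamber $\mathfrak a^+$, and $U$ is maximal unipotent. The flag variety is $\PP=G/P_c$, where $P_c$ is the normalizer of $U$ in $G_c$. The Iwasawa cocycle $\sigma:G\times\PP\to\mathfrak a$ and the Cartan projection $\kappa:G\to\mathfrak a^+$ are defined by
\[
gk\in K\exp(\sigma(g,kP_c))U\quad(k\in K),\qquad g\in K\exp(\kappa(g))K_c .
\]
We call $\mu$ \emph{Zariski dense} if its support generates a Zariski dense semigroup. Such a law is $F$-adapted.

We use two facts from \cite[(8.16), (13.4), (13.5), (13.10)]{BQbook}, collected in \cite[Section 3.4]{CDM}. First, $L(g)\le C(1+|\kappa(g)|)$ for a suitable metric on $\PP$. Second, if $\mu$ is Zariski dense and $\int|\kappa|\,d\mu<\infty$, then \eqref{contr} holds with $b=\infty$. By Remark \ref{remb}, it then holds with some finite $b$.

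\begin{Theorem}\label{iwasawa}
Let $\mu$ be Zariski dense in $G$ and let $H$ be admissible.
\begin{enumerate}
\item If $\int H(c|\kappa|)\,d\mu<\infty$ for some $c>0$, then the conclusions of Theorem \ref{main} hold for the Iwasawa cocycle. They also hold with $\kappa(A_k)$ in place of $\sigma(A_k,W_0)$, with the same $\lambda$ and $\Sigma$.
\item Conversely, suppose that $\sigma(A_n,x)-\sum_{i\le n}N_i=O(H^{-1}(n))$ almost surely, for some $x\in\PP$ and some iid Gaussian vectors $N_i$, not necessarily centered. Then $\int H(c|\kappa|)\,d\mu<\infty$ for some $c>0$.
\end{enumerate}
In particular, the Iwasawa cocycle satisfies the ASIP with rate $o(n^{1/p})$, $p>2$, if and only if $\int|\kappa|^p\,d\mu<\infty$. It satisfies the ASIP with rate $O(\log n)$ if and only if $\mu$ has an exponential moment.
\end{Theorem}

\begin{Remark}
Let $\mu$ be strongly irreducible and proximal on $GL_d(\R)$. The action on the projective space is then weakly contracting \cite[Proposition III.6.4]{BL}, and the norm cocycle satisfies $L(g)\le C(1+\log\max(\|g\|,\|g^{-1}\|))$. So Theorem \ref{main} and Corollary \ref{cor} apply to $\log\|A_nv\|$ for $v\ne0$. They also apply to $\log\|A_n\|$, which is within a constant of $\max_i\log\|A_ne_i\|$ for a basis $(e_i)$. The exponent $1+2/\beta$ of \cite{CDM24} is thereby replaced by $1/\beta$.
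\end{Remark}

\section{Proofs}\label{sec4}

The positive constants $c$ and $C$ may change from line to line. Couplings are glued together by means of regular conditional distributions and additional independent uniform variables. We write $\n(w)=(2\pi)^{-d/2}e^{-w\cdot w/2}$.

\subsection{Proof of Theorem \ref{gauss}}

In this subsection the constants $c,C$ depend only on $d$.

\subsubsection{Construction of the density}

Fix a smooth even function $\chi:\R^d\to[0,1]$, equal to $1$ for $|t|\le1$ and to $0$ for $|t|\ge2$. For $\Psi\in\mathcal A(R,\varepsilon)$, let
\[
\tilde q(w)=(2\pi)^{-d}\int\chi(t/R)\,e^{\Psi(it)-it\cdot w}\,dt .
\]
This function is entire. On $\R^d$ it is a real Schwartz function with integral $1$, but it may take negative values.

\begin{Lemma}\label{density}
If $\varepsilon$ is small enough and $R\ge R_0(\varepsilon)$, there is a probability density $q=\n e^{-V}$, with $V$ smooth, such that
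\[
|\nabla V(0)|\le\frac1R,\qquad|\nabla^2V(w)|\le\min\Big(\frac12,\frac{1+|w|}R\Big),\qquad\|q-\tilde q\|_{L^1}\le Ce^{-cR^2}.
\]
\end{Lemma}

\begin{proof}
Put $\Psi_*(z)=\Psi(z)-z\cdot z/2$. Cauchy's inequalities give $|\nabla\Psi_*(z)|\le C\varepsilon|z|^2/R$ and $|\nabla^2\Psi_*(z)|\le C\varepsilon|z|/R$ for $|z|\le3R$. For $\theta\in\R^d$ with $|\theta|\le R/4$, and $w\in\C^d$, set
\[
I(\theta,w)=(2\pi)^{-d}\int\chi(t/R)\,e^{\Psi(\theta+it)-(\theta+it)\cdot w}\,dt .
\]
Differentiate $I(\tau\theta,w)$ in $\tau\in[0,1]$ and integrate by parts in $t$. The derivative falls on $\chi$, so only the region $R\le|t|\le2R$ contributes. If $\theta\cdot\re w\ge-R$ and $|\im w|\le1$, the real part of the exponent in this region is at most $R^2/32-R^2/2+27\varepsilon R^2+3R$. Under these two conditions we therefore have
\begin{equation}\label{shift}
|I(\theta,w)-\tilde q(w)|\le e^{-R^2/3}.
\end{equation}

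\emph{The central region.} Let $w$ be real with $|w|\le R/5$. The map $\theta\mapsto w-\nabla\Psi_*(\theta)$ is a contraction of the real ball $|\theta|\le R/4$. Its fixed point satisfies $\nabla\Psi(\theta)=w$, $|\theta|\le2|w|$, $\Psi(\theta)\ge0$ and $0\le\theta\cdot w\le R^2/20$. For $v\in\C^d$ with $|v|\le1$,
\[
I(\theta,w+v)=e^{\Psi(\theta)-\theta\cdot(w+v)}(2\pi)^{-d}\int\chi(t/R)\,e^{-|t|^2/2+E(t)-it\cdot v}\,dt,
\]
where $E(t)=\Psi_*(\theta+it)-\Psi_*(\theta)-it\cdot\nabla\Psi_*(\theta)$. For $|t|\le2R$,
\[
|E(t)|\le C\varepsilon(|\theta|+|t|)|t|^2/R\le|t|^2/4 .
\]
The exponential in front of the integral has modulus at least $e^{-R^2/20-R/4}$. Together with \eqref{shift}, this gives
\[
\tilde q(w+v)=e^{\Psi(\theta)-\theta\cdot(w+v)}\,\n(v)\,(1+\delta_w(v)),\qquad|\delta_w(v)|\le C\varepsilon(1+|w|)/R\le1/2,
\]
with $\delta_w$ holomorphic. Hence $\tilde q>0$ on the real ball $|w|\le R/5$. On this ball put $V_0=-\log(\tilde q/\n)$. Cauchy's inequalities in $v$ yield
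\[
|\nabla^2V_0(w)|\le C\varepsilon(1+|w|)/R,\qquad|V_0(0)|+|\nabla V_0(0)|\le C\varepsilon/R,
\]
where the second bound uses that $\theta=0$ when $w=0$. In particular $|\nabla V_0|\le C\varepsilon R$ and $|V_0|\le C\varepsilon R^2$. So $V_1(w)=\chi(10w/R)V_0(w)$, extended by zero, satisfies the derivative bounds of the lemma when $\varepsilon$ is small. Moreover $\n e^{-V_1}=\tilde q$ for $|w|\le R/10$.

\emph{The tails.} Let $w$ be real with $|w|\ge R/10$, and take $\theta=Rw/(10|w|)$. Then $|I(\theta,w)|\le C\exp(-R^2/200+27\varepsilon R^2)$, so \eqref{shift} gives $|\tilde q(w)|\le Ce^{-cR^2}$. The derivatives of $\chi(t/R)e^{\Psi(it)}$ up to order $d+1$ are bounded, by Cauchy's inequalities, so we also have $|\tilde q(w)|\le CR^d|w|^{-d-1}$. These two bounds show that $\int_{|w|\ge R/10}|\tilde q|\le Ce^{-cR^2}$. The same estimate holds for $\n e^{-V_1}$, since $|V_1|\le C\varepsilon R^2$.

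Thus $\|\n e^{-V_1}-\tilde q\|_{L^1}\le Ce^{-cR^2}$. As $\int\tilde q=1$, it remains only to normalize $\n e^{-V_1}$.
\end{proof}

Fix $\varepsilon_0$ and $R_0$ as in the lemma. Item 1 of the theorem follows from the $L^1$ estimate, and the moment bound on $q$ follows from Lemma \ref{langevin}.

\subsubsection{The dyadic construction}

Put $R_k=2^{k/2}R$ and $\Psi_k(z)=2^k\Psi(2^{-k/2}z)$, so that $\Psi_k\in\mathcal A(R_k,\varepsilon_0)$. Let $\tilde q_k$ and $q_k=\n e^{-V_k}$ be the corresponding functions, with $q_0=q$. For an integrable function $g$, put $g^*(w)=2^{d/2}(g*g)(\sqrt2w)$.

The Fourier transform of $\tilde q_k^{\,*}-\tilde q_{k+1}$ is $(\chi^2-\chi)(t/R_{k+1})e^{\Psi_{k+1}(it)}$. It is supported in $R_{k+1}\le|t|\le2R_{k+1}$, and its derivatives up to order $d+1$ are $O(e^{-cR_k^2})$. Hence $\|\tilde q_k^{\,*}-\tilde q_{k+1}\|_{L^1}\le Ce^{-cR_k^2}$, and Lemma \ref{density} gives
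\begin{equation}\label{conv}
\|q_k^*-q_{k+1}\|_{L^1}\le Ce^{-cR^2}.
\end{equation}

Let $2^{h-1}<n\le2^h$. Consider the binary tree with leaves $1,\dots,2^h$ at level $0$ and root at level $h$. We assign a vector to each vertex, starting with a vector of density $q_h$ at the root. If a vertex of level $k+1$ has received $w$, we draw $u$ with density proportional to
\[
q_k\big((w+u)/\sqrt2\big)\,q_k\big((w-u)/\sqrt2\big),
\]
and assign $(w+u)/\sqrt2$ and $(w-u)/\sqrt2$ to its children. If $w$ had density $q_k^*$, the children would be independent with density $q_k$. By \eqref{conv} and induction on the level, the law of the values $(Z_i')_{i\le2^h}$ at the leaves is within $Cne^{-cR^2}$ of $q^{\otimes2^h}$ in total variation. By maximal coupling, it suffices to prove Item 2 for the $Z_i'$, with the bound $n^{-2}$.

Each draw has a density proportional to $e^{-|u|^2/2-Q(u)}$. At the root $Q=V_h$. Otherwise $Q(u)=V_k((w+u)/\sqrt2)+V_k((w-u)/\sqrt2)$, which is even in $u$. In all cases $|\nabla^2Q|\le1/2$, $|\nabla Q(0)|\le1$ and
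\begin{equation}\label{gradQ}
|\nabla Q(u)|\le C_1(1+|w|^2+|u|^2)/R_k,
\end{equation}
with the convention $w=0$, $k=h$ for the first draw.

We perform each draw by Lemma \ref{langevin}, using independent Brownian motions. Each $u$ then comes with a vector $\tilde u$, and these $2^h$ vectors are iid standard Gaussian. Let $(\Gamma_i)$ be the leaves obtained from the $\tilde u$ by the same linear rule. This rule is the orthogonal Haar transform, so the $\Gamma_i$ are iid standard Gaussian.

Fix a leaf $k$. Let $u_0,\dots,u_h$ be the successive draws along the branch leading to it, and let $w_0=0,w_1,\dots,w_h$ be the corresponding values of $w$. Only these draws contribute to the $k$-th partial sum, and the coefficient of $u_i$ is at most $2^{(h-i)/2}$ in absolute value. Hence
\[
\Big|\sum_{i\le k}(Z_i'-\Gamma_i)\Big|\le\frac1R\sum_{i=0}^hT_i,\qquad T_i=R_{h-i}|u_i-\tilde u_i| .
\]
Since $w_1=u_0$ and $w_{i+1}=(w_i\pm u_i)/\sqrt2$, Young's inequality gives $\sum|w_i|^2\le12\sum|u_i|^2$.

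Let $\tau=1/(96C_1)$. By Lemma \ref{langevin} and \eqref{gradQ}, the conditional expectations of $e^{|u_i|^2/8}$ and of $e^{\tau(T_i-C_1|w_i|^2)}$, given the previous draws, are at most $C$. By the Cauchy--Schwarz inequality,
\[
\Big(\E e^{\frac\tau2\sum T_i}\Big)^2\le\E e^{\tau\sum(T_i-C_1|w_i|^2)}\ \E e^{\sum|u_i|^2/8}\le C^{2(h+1)} .
\]
Markov's inequality and a union bound over the leaves complete the proof.\qed

\subsection{Proof of Theorem \ref{main}}

From now on the constants may depend on $H$, $\mu$, $\sigma$ and the action. They do not depend on the starting point or on the truncation index $j$ introduced below.

\subsubsection{Preliminaries}

We first reduce the proof to a deterministic starting point $x$, under the assumptions
\begin{equation}\label{red}
n_0=1,\qquad\mu(s^{-1}(\f))\ge\frac1{2|F|}\quad\text{for all }\f\in F .
\end{equation}

Condition \eqref{contr} passes from $(n_0,b)$ to $(kn_0,kb)$. The law $s(\mu^{*n_0|F|})$ charges the identity, so its convolution powers converge to the uniform law on a subgroup $F'$. For a large multiple $r$ of $n_0|F|$, we therefore obtain \eqref{red} on replacing $\mu$, $G$, $F$, $X$ by $\mu^{*r}$, $s^{-1}(F')$, $F'$, $f^{-1}(F'f(x))$. The moment assumption is preserved, with a smaller $c$, because $L(g_r\cdots g_1)\le2\sum L(g_i)$.

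To return to $\mu$, split each Gaussian vector into $r$ iid Gaussian summands. The additional error is at most $C\max_{k\le n}(L(Y_k)+|N_k|)$. This is $O(H^{-1}(n))$ almost surely by the Borel--Cantelli lemma, and in $L^1$ by \eqref{tail} below.

This gives a pair $(\lambda,\Sigma)$ and a Gaussian sequence for each fiber. The pair is determined by the law of large numbers and the law of the iterated logarithm. Since
\[
\sigma(A_{n+1},x)=\sigma(Y_{n+1}\cdots Y_2,Y_1x)+\sigma(Y_1,x),
\]
it is unchanged when the fiber is moved by an element of the support of $s(\mu)$. As $\mu$ is $F$-adapted, it is the same for all fibers. A random $W_0$ is then handled by conditioning.

So assume \eqref{red}. We rescale $\dd$ so that $\dd\le1$. We also replace $H$ by $H(c\,\cdot)$, with $c$ small, and $L$ by $\max(L,x_0)$, with $x_0$ large. We may then assume that $\int H(L)\,d\mu<\infty$, that $L\ge x_0$, and that on $[x_0,\infty[$ we have $H>1$ and both monotonicity conditions. In particular, for $y\ge x_0$,
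\begin{equation}\label{tail}
\int L\,{\bf 1}_{L>y}\,d\mu\le Cy/H(y).
\end{equation}
Let $\ell(g,x,x')$ be the integrand in \eqref{contr}, so that $|\ell|\le b+L(g)$. Fix $\alpha\in\,]0,1/4]$ such that $\int\ell(g,x,x')\,\mu(dg)\le-3\alpha$ whenever $x\sim x'$.

The following estimate is a special case of \cite[Proposition 3.8]{CDM}. We include a short proof.

\begin{Lemma}\label{start}
We have $\ \sup_{x\sim x'}\sum_{k\ge0}\E|\sigma(Y_{k+1},A_kx)-\sigma(Y_{k+1},A_kx')|<\infty$.
\end{Lemma}

\begin{proof}
We have $\log\dd(A_kx,A_kx')\le M_k-3\alpha k$, where $M_k$ is the martingale part of the sum $\sum_{i\le k}\ell(Y_i,A_{i-1}x,A_{i-1}x')$. By Burkholder's inequality, $\P(M_k>\alpha k)\le Ck^{-p/2}$. Distinguishing whether $M_k>\alpha k$ and whether $L(Y_{k+1})>\alpha k$, we bound the $k$-th term of the series by
\[
Ck^{-p/2}+2\int L\,{\bf 1}_{L>\alpha k}\,d\mu+e^{-\alpha k}.
\]
This is summable because $p>2$.
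\end{proof}

\subsubsection{Truncation and transfer operators}

Let $0<\eta\le(p-2)/(10p)$, to be fixed below, and put $\delta=1/2-1/p-4\eta>0$. For large $j$, set
\[
y_j=2^j,\qquad n_j=H(y_j),\qquad\gamma_j=\eta\,\frac{\log n_j}{y_j}.
\]
Then $\gamma_j/2\le\gamma_{j+1}\le\gamma_j\le C\eta$, $\ y_j\le Cn_j^{1/p}$ and $n_{j+1}\ge2^pn_j$.

For each $\f\in F$, choose $g_\f\in s^{-1}(\f)$ with $L(g_\f)<\infty$. The \emph{$j$-th truncation} of $g$ is $g$ if $L(g)\le y_j$, and $g_{s(g)}$ otherwise. It preserves $s(g)$ and, for large $j$, does not increase $L$. Let $\mu_j$ be the image of $\mu$ under this map. When $j$ is fixed, $\bar Y_k$ denotes the truncation of $Y_k$, and $\bar A_k=\bar Y_k\cdots\bar Y_1$.

As $(\log H(x))/x$ is non-increasing,
\begin{equation}\label{expmom}
e^{\gamma_jL}\le H(L)^\eta\ \text{ if }L\le y_j,\qquad\text{and hence}\qquad\int L^2e^{4\gamma_jL}\,d\mu_j\le C,
\end{equation}
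with $C$ independent of $\eta$.

For $0<\gamma\le1$, define a metric $\rho=\rho_\gamma$ on $X$ by $\rho=\dd^\gamma$ within a fiber and $\rho=2$ between different fibers. Let $\B_\gamma$ be the Banach algebra of complex $\rho$-Lipschitz functions, with norm $\|\varphi\|=\|\varphi\|_\infty+[\varphi]$, where $[\varphi]$ is the Lipschitz constant. Put
\[
P_{j,z}\varphi(x)=\int e^{z\cdot\sigma(g,x)}\varphi(gx)\,\mu_j(dg),\qquad z\in\C^d .
\]

For large $j$ and $x\sim x'$, we have $\int\ell\,d\mu_j\le-2\alpha$. By \eqref{expmom}, $\int e^{\gamma\ell}d\mu_j\le1-2\alpha\gamma+C\gamma^2$ for $\gamma\le\gamma_j$. We now fix $\eta$ so small that $\gamma_j\le1$ and
\begin{equation}\label{mean}
\int\rho(gx,gx')\,\mu_j(dg)\le(1-\alpha\gamma)\rho(x,x')\qquad(x\sim x',\ \gamma\le\gamma_j).
\end{equation}
If $x$ and $x'$ lie in different fibers, then by \eqref{red} we can couple two elements $g,g'$ of law $\mu_j$ so that $f(gx)=f(g'x')$ with probability at least $1/2$. For this coupling $\E\rho(gx,g'x')\le\frac34\rho(x,x')$. Therefore
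\begin{equation}\label{gap}
[P_{j,0}\varphi]\le(1-\alpha\gamma)[\varphi]\qquad(\gamma\le\gamma_j).
\end{equation}

Next, since $\min(2L,e^L\dd)\le2Le^{\gamma L}\dd^\gamma$, we have for all $x,x'$
\begin{equation}\label{holder}
|\sigma(g,x)-\sigma(g,x')|\le2L(g)e^{\gamma L(g)}\rho(x,x').
\end{equation}
For $|z|\le\gamma$ it follows that $\|e^{z\cdot\sigma(g,\cdot)}-1\|\le3|z|Le^{2\gamma L}$. Also $\|\varphi(g\,\cdot)\|\le e^{\gamma L}\|\varphi\|$. So the operator $\varphi\mapsto e^{z\cdot\sigma(g,\cdot)}\varphi(g\,\cdot)$ has norm at most $4e^{4\gamma L}$. Two consecutive truncations differ only where $y_j<L\le y_{j+1}$. Using \eqref{expmom}, we obtain
\begin{align}
\|P_{j,z}-P_{j,0}\|&\le C|z|&&\text{on }\B_\gamma,\text{ for }|z|\le\gamma\le\gamma_j,\label{pert1}\\
\|P_{j+1,z}-P_{j,z}\|&\le8\int H(L)^{4\eta}{\bf 1}_{L>y_j}\,d\mu\le Cn_j^{4\eta-1}&&\text{on }\B_{\gamma_{j+1}},\text{ for }|z|\le\gamma_{j+1}.\label{pert2}
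\end{align}

By \eqref{gap} and \eqref{pert1}, Lemma \ref{perturb} applies on $\B_{\gamma_j}$. For $|z|\le c\gamma_j$ it provides an eigenvalue $e^{\Lambda_j(z)}$ of $P_{j,z}$, an eigenfunction $h_{j,z}$ and a projection $\Pi_{j,z}$, with
\begin{equation}\label{spec}
\|h_{j,z}\|+\|\Pi_{j,z}\|\le C,\qquad\|P_{j,z}^k-e^{k\Lambda_j(z)}\Pi_{j,z}\|\le C\gamma_j^{-1}e^{-ck\gamma_j}.
\end{equation}
The eigenfunction is normalized by $h_{j,z}(x_*)=1$ at a fixed point $x_*$. Both $\Lambda_j$ and $h_{j,z}$ are holomorphic in $z$, and by uniqueness they are real for real $z$. Put $\lambda_j=\nabla\Lambda_j(0)$ and $\Sigma_j=\nabla^2\Lambda_j(0)$.

\begin{Lemma}\label{cumul}
There are $\lambda\in\R^d$ and a positive semidefinite $\Sigma$ such that, for large $j$:
\begin{enumerate}
\item $|\lambda_j-\lambda|\le Cy_j/n_j$ and $|\Sigma_j-\Sigma|\le Cy_jn_j^{-1/2-\delta}$.
\item For all $x$, all $k\ge1$ and all real $z$ with $|z|\le\gamma_j$,
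\[
\E|\sigma(\bar A_k,x)-k\lambda_j|^2\le Ck,\qquad\E e^{z\cdot(\sigma(\bar A_k,x)-k\lambda_j)}\le Ce^{Ck|z|^2}.
\]
\item $|\Lambda_j(z)-z\cdot\lambda_j-\frac12z\cdot\Sigma_jz|\le C|z|^3/\gamma_j$ for complex $z$ with $|z|\le c\gamma_j$.
\item If $\Sigma v=0$, then $\sup_x\E\sup_n|v\cdot(\sigma(A_n,x)-n\lambda)|<\infty$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\psi_j=\nabla_zh_{j,z}|_{z=0}$, and let $\nu_j$ be the invariant probability of $P_{j,0}$. Put
\[
\sigma_j(g,x)=\sigma(g,x)-\lambda_j+\psi_j(gx)-\psi_j(x).
\]
Near $z=0$, the eigenvalue equation reads
\[
\int\exp\big(z\cdot\sigma(g,x)-\Lambda_j(z)+\log h_{j,z}(gx)-\log h_{j,z}(x)\big)\mu_j(dg)=1.
\]
Differentiate it once and twice at $0$, and integrate the second identity against $\nu_j$. This gives
\begin{equation}\label{poisson}
\int\sigma_j(g,x)\,\mu_j(dg)=0,\qquad\Sigma_j=\iint\sigma_j\sigma_j^t\,d\mu_j\,d\nu_j .
\end{equation}

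To compare $j$ with $j+1$, apply Lemma \ref{perturb} around $P_{j,0}$ on $\B_{\gamma_{j+1}}$. Since $n_j^{4\eta-1}=o(\gamma_{j+1})$, it covers both $P_{j,z}$ and $P_{j+1,z}$ for $|z|\le c\gamma_{j+1}$. As $\B_{\gamma_j}\subset\B_{\gamma_{j+1}}$, uniqueness shows that the eigenvalues and eigenfunctions it provides agree, near $z=0$, with those already defined. By \eqref{pert2}, the eigenvalues differ by $O(n_j^{4\eta-1})$ and the eigenfunctions by $O(\gamma_j^{-1}n_j^{4\eta-1})$. Cauchy's inequalities in $z$ and the bound $\gamma_j^{-1}\le Cy_j$ give
\[
|\lambda_{j+1}-\lambda_j|+\|\psi_{j+1}-\psi_j\|_\infty+|\Sigma_{j+1}-\Sigma_j|\le Cy_j^2n_j^{4\eta-1}.
\]
The right-hand side decreases at least geometrically, because $p(1-4\eta)>2$. Hence $\lambda_j\to\lambda$, $\Sigma_j\to\Sigma$, and $\psi_j$ converges uniformly to a continuous function $\psi$. The bound on $\Sigma_j-\Sigma$ follows from $y_j\le Cn_j^{1/p}$.

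Put $\sigma_\infty(g,x)=\sigma(g,x)-\lambda+\psi(gx)-\psi(x)$, and let $\nu$ be a weak limit point of $(\nu_j)$. Then $\nu$ is $\mu$-invariant, and it gives mass $1/|F|$ to each fiber. Since $L\in L^2(\mu)$, the integrals with respect to $\mu_j$ in \eqref{poisson} converge uniformly in $x$ to continuous functions. Therefore
\[
\int\sigma_\infty(g,x)\,\mu(dg)=0,\qquad\Sigma=\iint\sigma_\infty\sigma_\infty^t\,d\mu\,d\nu .
\]
By invariance of $\nu_j$,
\[
\lambda_j-\lambda=\iint\sigma_\infty\,d\mu_j\,d\nu_j=\iint\sigma_\infty\,d(\mu_j-\mu)\,d\nu_j .
\]
This is $O(y_j/n_j)$ by \eqref{tail}, which proves Item 1.

The $\psi_j$ are uniformly bounded. So $\sigma(\bar A_k,x)-k\lambda_j$ differs by a bounded amount from the martingale $\sum_{i\le k}\sigma_j(\bar Y_i,\bar A_{i-1}x)$, and $|\sigma_j|\le L+C$. By \eqref{expmom} and \eqref{poisson}, $\int e^{z\cdot\sigma_j(g,x)}\mu_j(dg)\le1+C|z|^2$ for real $z$ with $|z|\le\gamma_j$. Item 2 follows.

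For complex $z$ with $|z|\le c\gamma_j$, Item 2 gives
\[
|e^{k\Lambda_j(z)}|=|P_{j,z}^kh_{j,z}(x_*)|\le C\exp(k\re z\cdot\lambda_j+Ck|z|^2).
\]
Letting $k\to\infty$, we get $\re(\Lambda_j(z)-z\cdot\lambda_j)\le C\gamma_j^2$. By the Borel--Carath\'eodory inequality on complex lines through $0$, we have $|\Lambda_j(z)-z\cdot\lambda_j|\le C\gamma_j^2$ on the ball of half the radius. Cauchy's inequalities give Item 3.

Finally, if $\Sigma v=0$, then $v\cdot\sigma_\infty=0$ almost everywhere for $\mu\otimes\nu$. So for $\nu$-almost every $x$,
\[
v\cdot(\sigma(A_n,x)-n\lambda)=v\cdot(\psi(x)-\psi(A_nx))\quad\text{for all $n$, almost surely.}
\]
Every fiber contains such a point, so Lemma \ref{start} gives Item 4.
\end{proof}

By Item 4, the component of the cocycle in $\ker\Sigma$ needs no Gaussian approximation. Projecting $\sigma$ onto the range of $\Sigma$ amounts to restricting $\Lambda_j$ to that subspace. We may therefore assume from now on that $\Sigma$ is invertible. The matrices $\Sigma_j^{\pm1/2}$ are then bounded for large $j$.

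\subsubsection{Approximate regeneration}

\begin{Proposition}\label{block}
Let $j$ be large, $n=\lfloor n_j\rfloor$ and $x\in X$. One can couple $(Y_k)_{k\le n}$ with iid standard Gaussian vectors $(\zeta_k)_{k\le n}$ so that
\[
\P\Big(\max_{k\le n}\Big|\sigma(\bar A_k,x)-k\lambda_j-\Sigma_j^{1/2}\sum_{i\le k}\zeta_i\Big|>Cy_j\Big)\le Cn^{-2}.
\]
\end{Proposition}

\begin{proof}
Write $y=y_j$, $\gamma=\gamma_j$, $\rho=\rho_\gamma$, and
\[
\xi_k(g,x')=\Sigma_j^{-1/2}(\sigma(g,x')-k\lambda_j),\qquad S_k=\xi_k(\bar A_k,x),\qquad W_k=\bar A_kx .
\]
For a small constant $\varepsilon_1$ and a large constant $K_0$, put
\[
m=\lceil K_0\gamma^{-2}\log n\rceil,\qquad R=\varepsilon_1\gamma\sqrt m,\qquad\Psi(z)=m\,\Lambda_j\Big(\frac{\Sigma_j^{-1/2}z}{\sqrt m}\Big)-\sqrt m\,\lambda_j\cdot\Sigma_j^{-1/2}z .
\]
For large $j$ we have $m\le n$. By Item 3 of Lemma \ref{cumul}, we can fix $\varepsilon_1$, independently of $K_0$ and $j$, so that $\Psi\in\mathcal A(R,\varepsilon_0)$. Let $q$ be the density given by Theorem \ref{gauss}. Note that $R^2\ge\varepsilon_1^2K_0\log n$, $\ m\gamma\ge K_0\log n$ and $\gamma^{-1}\le Cn$.

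\medskip
\emph{Step 1: one block.} Let $\Gamma$ be standard Gaussian and let $Z$ have density $q$, the two being independent of each other and of the walk. On $X\times\R^d$, consider the laws
\[
\pi=\mathcal L\Big(W_m,\frac{S_m}{\sqrt m}+\Gamma\Big),\quad
\pi'=\mathcal L\Big(W_{2m},\frac{S_{2m}}{\sqrt m}+\Gamma\Big),\quad
\pi''=\mathcal L\Big(W_m,\frac{S_m}{\sqrt m}+\Gamma+Z\Big).
\]
Their second moments are bounded by $C$. We claim that, if $K_0$ is large enough, the Kantorovich distance between $\pi'$ and $\pi''$ for the metric $\rho(x',x'')+|w'-w''|$ is at most $Cn^{-4}$.

For $\varphi\in\B_\gamma$, $|t|\le R$ and $l\in\{1,2\}$, \eqref{spec} gives
\[
\E\big[\varphi(W_{lm})e^{it\cdot S_{lm}/\sqrt m}\big]=e^{l\Psi(it)}\,\Pi_{j,z}\varphi(x)+O\big(\gamma^{-1}e^{-cm\gamma}\|\varphi\|\big),\qquad z=\frac{i\Sigma_j^{-1/2}t}{\sqrt m}.
\]
Here $|e^{\Psi(it)}|\le1$. By Item 1 of Theorem \ref{gauss}, the difference
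\[
J_\varphi(t)=\E\big[\varphi(W_{2m})e^{it\cdot S_{2m}/\sqrt m}\big]-\hat q(t)\,\E\big[\varphi(W_m)e^{it\cdot S_m/\sqrt m}\big]
\]
therefore satisfies $|J_\varphi(t)|\le C\vartheta\|\varphi\|$ for $|t|\le R$, where $\vartheta=n^{1-cK_0}$. For every $t$ we have $|J_\varphi(t)|\le2\|\varphi\|$. Decreasing $c$ if necessary, we get
\begin{equation}\label{fourier}
\int e^{-|t|^2/2}|J_\varphi(t)|\,dt\le C\vartheta\|\varphi\| .
\end{equation}

Let $\Theta$ be $1$-Lipschitz on $X\times\R^d$ with $\Theta(x_*,0)=0$. Then $\|\Theta(\cdot,w)\|\le3+|w|$. Writing the density of $\Gamma$ as a Fourier integral, we have for $T\ge1$
\[
(\pi'-\pi'')(\Theta{\bf 1}_{|w|\le T})=(2\pi)^{-d}\int_{|w|\le T}\int e^{-it\cdot w-|t|^2/2}J_{\Theta(\cdot,w)}(t)\,dt\,dw .
\]
By \eqref{fourier}, this is $O(\vartheta T^{d+1})$. By the second moment bounds, the region $|w|>T$ contributes $O(1/T)$. Take $T=\vartheta^{-1/(d+2)}$. The claim now follows from Kantorovich duality when $K_0$ is large. We fix $K_0$ accordingly, and so large that the bound in Item 2 of Theorem \ref{gauss} is at most $Cn^{-2}$.

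By the claim and gluing, there is a Markov kernel $\mathsf K$ from $X\times\R^d$ to $X\times\R^d\times\R^d$ with the following property. If the input $(W^*,E^*)$ has law $\pi'$, then the output $(W,E,Z)$ has law $\pi\otimes q$, and
\begin{equation}\label{kernel}
\E\big[\rho(W^*,W)+|E^*-E-Z|\big]\le Cn^{-4}.
\end{equation}

\medskip
\emph{Step 2: iteration.} Put $B_i=\bar Y_{(i+1)m}\cdots\bar Y_{im+1}$ and $(\hat W_1,E_1)=(W_m,S_m/\sqrt m+\Gamma)$. Given $(\hat W_i,E_i)$, let $(\hat W_{i+1},E_{i+1},Z_i)$ be the output of $\mathsf K$, drawn with new independent randomness, for the input
\begin{equation}\label{input}
\big(B_i\hat W_i,\ E_i+\xi_m(B_i,\hat W_i)/\sqrt m\big).
\end{equation}
We check by induction that $(\hat W_i,E_i,Z_1,\dots,Z_{i-1})$ has law $\pi\otimes q^{\otimes(i-1)}$. Suppose this holds for $i$. The vector in question is independent of $B_i$. By the cocycle property, the input \eqref{input} then has law $\pi'$, and it is independent of $Z_1,\dots,Z_{i-1}$. So the output has law $\pi\otimes q$ and is independent of $Z_1,\dots,Z_{i-1}$, as required. Thus the $Z_i$ are iid with density $q$, and every $E_i$ has the law of $S_m/\sqrt m+\Gamma$.

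Points in different fibers remain in different fibers under the action. So by \eqref{mean}, applying the same element of law $\mu_j$ to two points does not increase their mean $\rho$-distance. With \eqref{kernel}, this gives $\E\rho(\hat W_i,W_{im})\le Cin^{-4}$. By \eqref{holder} and \eqref{expmom}, it follows that
\[
\E|\xi_m(B_i,\hat W_i)-\xi_m(B_i,W_{im})|\le Cmin^{-4}.
\]
Now $\xi_m(B_i,W_{im})=S_{(i+1)m}-S_{im}$. Summing over $i$ and using \eqref{kernel} again, we obtain for $1\le l\le n/m$
\begin{equation}\label{tele}
S_{lm}-\sqrt m\sum_{i<l}Z_i=\sqrt m\,(E_l-\Gamma)+e_l,\qquad\E\max_{l\le n/m}|e_l|\le Cn^{-2}.
\end{equation}

\medskip
\emph{Step 3: Gaussian approximation.} Couple $(Z_i)_{i\le n}$ with $(\Gamma_i)_{i\le n}$ by Theorem \ref{gauss}. Outside an event of probability $Cn^{-2}$,
\[
\sqrt m\,\max_{l\le n}\Big|\sum_{i\le l}(Z_i-\Gamma_i)\Big|\le\frac{C\sqrt m\log n}R\le Cy .
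\]
Choose iid standard Gaussian vectors $\zeta_k$ with $\sum_{im<k\le(i+1)m}\zeta_k=\sqrt m\,\Gamma_i$ for $i\ge1$.

By Item 2 of Lemma \ref{cumul} with $|z|=c\gamma$, any increment of $(S_k)$ over at most $m$ steps exceeds $C'y$ in norm with probability at most $C\exp(Cm\gamma^2-cC'\gamma y)$. Since $m\gamma^2\le C\log n$ and $\gamma y\ge\eta\log n$, this is at most $Cn^{-3}$ for a large constant $C'$. The same bound holds for $\sqrt m\,\Gamma$ and for sums of at most $m$ of the $\zeta_k$. It therefore holds for each $\sqrt m\,E_l$ as well, after increasing $C'$.

A union bound now controls the right-hand side of \eqref{tele}, the first block, and the incomplete block containing $k$. We get $\max_{k\le n}|S_k-\sum_{i\le k}\zeta_i|\le Cy$ outside an event of probability $Cn^{-2}$.
\end{proof}

\subsubsection{End of the proof}

Fix a point $x_\f$ in each fiber and a large integer $j_0$. For $j>j_0$, let $I_j$ be the set of integers in $]n_{j-1},n_j]$, let $t_j=\lfloor n_{j-1}\rfloor$, and let $\f_j=f(A_{t_j}x)$.

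Conditionally on all that has been constructed up to time $t_j$, we draw $(\zeta_k)_{k\in I_j}$ given $(Y_k)_{k\in I_j}$ according to the coupling of Proposition \ref{block}. We use the starting point $x_{\f_j}$ and keep the first $|I_j|$ steps of that coupling. The conditional law of these vectors given the past is standard Gaussian. Completing them by independent vectors for $k\le n_{j_0}$, we obtain an iid sequence $(\zeta_k)_{k\ge1}$. It depends on $x$ only through $f(x)$. Put $N_k=\Sigma^{1/2}\zeta_k$ and
\[
D_j=\max_{k\in I_j}\Big|\sigma(A_k,x)-\sigma(A_{t_j},x)-(k-t_j)\lambda-\sum_{t_j<i\le k}N_i\Big| .
\]
We bound $D_j$ by the sum of the maximal errors made on $I_j$ in four successive replacements.
\begin{enumerate}
\item Replace the starting point $A_{t_j}x$ by $x_{\f_j}$. By Lemma \ref{start}, the error has mean at most $C$. It exceeds $y_j$ with probability at most $C2^{-j}$.

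\item Replace $Y_k$ by $\bar Y_k$ for $k\in I_j$. The error vanishes outside an event of probability $n_j\mu(L>y_j)$. These probabilities are summable, since $\sum_jn_j{\bf 1}_{L>y_j}\le CH(L)$.

To bound the mean of the error, truncate the $Y_k$ one at a time, in increasing order of $k$. Truncating $Y_k$ has an effect only if $L(Y_k)>y_j$. It then changes the $k$-th increment by at most $2L(Y_k)$ and moves the position within its fiber. The later steps are not yet truncated, so Lemma \ref{start} applies to them. By \eqref{tail}, the mean error is at most
\[
n_j\int(2L+C){\bf 1}_{L>y_j}\,d\mu\le Cy_j .
\]

\item Replace the truncated cocycle by the Gaussian walk with drift $\lambda_j$ and covariance $\Sigma_j$. By Proposition \ref{block}, the error exceeds $Cy_j$ with probability at most $Cn_j^{-2}$. Its $L^2$ norm is trivially at most $Cn_j$. By the Cauchy--Schwarz inequality, its mean is at most $Cy_j$.

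\item Replace $(\lambda_j,\Sigma_j^{1/2})$ by $(\lambda,\Sigma^{1/2})$. By Item 1 of Lemma \ref{cumul}, the drift contributes at most $Cy_j$. As $\Sigma$ is invertible, $|\Sigma_j^{1/2}-\Sigma^{1/2}|\le Cy_jn_j^{-1/2-\delta}$. By Doob's inequality, the Gaussian part has mean at most $Cy_jn_j^{-\delta}$. It exceeds $y_j$ with probability at most $Cn_j^{-\delta}$.
\end{enumerate}
Hence $\E D_j\le Cy_j$ and $\sum_j\P(D_j>Cy_j)<\infty$. For $n\in I_j$ we have
\[
\Delta_n\le\Delta_{\lfloor n_{j_0}\rfloor}+\sum_{j_0<i\le j}D_i,\qquad\sum_{i\le j}y_i\le2y_j\le4H^{-1}(n).
\]
Item 2 of the theorem follows, and Item 1 follows from the Borel--Cantelli lemma.\qed

\subsection{Proofs of Corollary \ref{cor} and Theorem \ref{iwasawa}}

\subsubsection{Proof of Corollary \ref{cor}}

In the last two cases, take $H(x)=\exp(x^\beta)$, with $\beta=1$ in the last one. If $\int L^p\,d\mu<\infty$, there is a concave, increasing and unbounded function $\omega\ge1$ with $\int L^p\omega(L)\,d\mu<\infty$. The function $H(x)=x^p\omega(x)$ satisfies $(\log H)'\le(p+1)/x$, so it is admissible. Moreover $H^{-1}(n)=o(n^{1/p})$.\qed

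\subsubsection{Proof of Theorem \ref{iwasawa}}

Let $\oo=P_c$ be the base point of $\PP$, let $U^-$ be the unipotent subgroup opposite to $U$, and let $\mathcal O=U^-\oo$ be the big Bruhat cell. It is a Zariski open subset of $\PP$ contained in the fiber of $\oo$. Write $g=k_1e^{\kappa(g)}k_2$ with $k_1\in K$ and $k_2=k_2(g)\in K_c$.

We use the following standard estimate. For every compact set $\mathcal K\subset\mathcal O$, there is $M$ such that
\begin{equation}\label{cartan}
k_2(g)x\in\mathcal K\quad\Longrightarrow\quad|\sigma(g,x)-\kappa(g)|\le M .
\end{equation}
Indeed, write $a=\kappa(g)$ and $k_2x=u\oo$ with $u\in U^-$. The cocycle property gives
\[
\sigma(g,x)=\sigma(e^a,u\oo)=a+\sigma(e^aue^{-a},\oo)-\sigma(u,\oo).
\]
Both $u$ and $e^aue^{-a}$ stay in a compact set, because $a\in\mathfrak a^+$.

\medskip
\emph{Item 1.} Theorem \ref{main} applies to the Iwasawa cocycle by the facts recalled in Section \ref{sec3}. Let $\mathcal K$ be a compact neighborhood of $\oo$ in $\mathcal O$. By compactness of $K_c$, there are points $x_1,\dots,x_r$ in the fiber of $\oo$ such that every $k\in K_c$ maps one of them into $\mathcal K$. By \eqref{cartan}, for each $n$ the vector $\kappa(A_n)$ is within $M$ of one of the $\sigma(A_n,x_i)$. The same Gaussian sequence approximates these $r$ processes, so it also approximates $\kappa(A_n)$.

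\medskip
\emph{Item 2.} Let $k\in K_c$ and $x'\in\PP$. The set $\{g:kgx'\in\mathcal O\}$ is non-empty and Zariski open, so it meets the semigroup generated by the support of $\mu$. Hence $\P(kA_lx'\in\mathcal O')>0$ for some $l\ge1$ and some open set $\mathcal O'$ that is relatively compact in $\mathcal O$. This probability is lower semicontinuous in $(k,x')$. By compactness, there are $l_0$, $c_0>0$ and a compact set $\mathcal K\subset\mathcal O$ such that
\[
\sum_{l=1}^{l_0}\P(kA_lx'\in\mathcal K)\ge c_0\qquad\text{for all }k\in K_c,\ x'\in\PP .
\]
With \eqref{cartan} and independence, this gives, for all $n$ and $t$,
\begin{equation}\label{lower}
\P\Big(\max_{n<i\le n+l_0+1}|\sigma(Y_i,A_{i-1}x)|>t\ \Big|\ Y_1,\dots,Y_n\Big)\ge\frac{c_0}{l_0}\,\mu(|\kappa|>t+M).
\end{equation}

Since $|N_n|=O(\sqrt{\log n})$ almost surely, the assumption implies that $\sigma(Y_n,A_{n-1}x)=O(H^{-1}(n))$ almost surely. Take $n=(l_0+1)r$ and $t=C'H^{-1}(r)$ in \eqref{lower}, for large integers $r$. If $C'$ is large enough, then with positive probability only finitely many of these events occur. L\'evy's conditional Borel--Cantelli lemma yields
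\[
\sum_r\mu\big(|\kappa|>C'H^{-1}(r)+M\big)<\infty .
\]
Hence $\int H(c|\kappa|)\,d\mu<\infty$ for some $c>0$. The last assertions of the theorem follow from Corollary \ref{cor} and from Item 2 with $H(x)=x^p$ or $H(x)=e^x$.\qed

\section{Appendix}

The first lemma is the classical synchronous coupling of Langevin diffusions.

\begin{Lemma}\label{langevin}
Let $Q:\R^d\to\R$ be smooth, with $|\nabla^2Q|\le1/2$ and $|\nabla Q(0)|\le1$. From a two-sided Brownian motion $B$ one can construct a vector $u$ with density proportional to $e^{-|u|^2/2-Q(u)}$, and a standard Gaussian vector $\tilde u$ that depends only on $B$ and not on $Q$, such that
\[
\E e^{|u|^2/8}\le C(d),\qquad\E e^{\tau|u-\tilde u|}\le\E e^{\tau|\nabla Q(u)|}\quad\text{for all }\tau>0 .
\]
If $Q$ depends measurably on a parameter, then so does $u$.
\end{Lemma}

\begin{proof}
The first bound follows from $|Q(u)-Q(0)|\le|u|+|u|^2/4$. The equation
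\[
du_t=-(u_t+\nabla Q(u_t))\,dt+\sqrt2\,dB_t
\]
has a Lipschitz drift, and two solutions driven by $B$ approach each other at rate $e^{-t/2}$. Its solution started from $0$ at time $-T$ therefore converges in $L^2$, as $T\to\infty$, to a stationary solution $(u_t)_{t\in\R}$ whose marginal is the prescribed law. This construction is measurable in any parameter.

Take $u=u_0$ and $\tilde u=\sqrt2\int_{-\infty}^0e^t\,dB_t$. Then $u-\tilde u=-\int_{-\infty}^0e^t\,\nabla Q(u_t)\,dt$. Jensen's inequality and stationarity give the second bound.
\end{proof}

The second lemma is standard perturbation theory, with the dependence on the gap made explicit.

\begin{Lemma}\label{perturb}
Let $0<\gamma\le1$, $0<\alpha\le1/4$ and $x_*\in X$. Let $P$ be a Markov operator acting on $\B_\gamma$, with $[P\varphi]\le(1-\alpha\gamma)[\varphi]$. There are constants $c,C$, depending only on $\alpha$, such that the following holds.

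Every operator $T$ with $\|T-P\|<2c\gamma$ has exactly one spectral value $e^{\Lambda(T)}$ in the disc $|\zeta-1|<\alpha\gamma/4$. It is a simple eigenvalue, with spectral projection $\Pi_T$ and eigenfunction $h_T$ normalized by $h_T(x_*)=1$. These depend holomorphically on $T$, and
\[
|\Lambda(T)|\le C\gamma,\qquad\|h_T\|+\|\Pi_T\|\le C,\qquad\|T^k-e^{k\Lambda(T)}\Pi_T\|\le C\gamma^{-1}e^{-ck\gamma}.
\]
If $T$ and $T'$ are both within $c\gamma$ of $P$, then
\[
|\Lambda(T)-\Lambda(T')|+\gamma\|h_T-h_{T'}\|\le C\|T-T'\| .
\]
\end{Lemma}

\begin{proof}
The operator $P$ has a unique invariant probability $\nu$. With $\Pi\varphi=\nu(\varphi)1$, we have $\|P^k-\Pi\|\le3(1-\alpha\gamma)^k$. Hence
\[
(\zeta-P)^{-1}=\frac\Pi{\zeta-1}+\sum_{k\ge0}\zeta^{-k-1}(P^k-\Pi)
\]
has norm at most $C/\gamma$ when $|\zeta|\ge1-\alpha\gamma/2$ and $|\zeta-1|\ge\alpha\gamma/4$. If $c$ is small, a Neumann series gives the same bound for $(\zeta-T)^{-1}$.

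Integrating the resolvent over the circle $|\zeta-1|=\alpha\gamma/4$ defines $\Pi_T$, and $\|\Pi_T-\Pi\|\le C\|T-P\|/\gamma\le1/2$. So $\Pi_T$ has rank one, and we may take $h_T=\Pi_T1/(\Pi_T1)(x_*)$. Integrating $\zeta^k(\zeta-T)^{-1}$ over the circle $|\zeta|=1-\alpha\gamma/2$ gives the bound on $T^k$. The last assertion follows from Cauchy's inequalities on complex lines in the space of operators.
\end{proof}

\end{document}
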